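\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\KVar}{KVar}
\DeclareMathOperator{\KSt}{KSt}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
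\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Motivic classes of de Rham and Dolbeault moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that, for every smooth complex projective variety and every reductive group, the moduli stacks of integrable connections and of semistable Higgs bundles with vanishing rational Chern classes are piecewise isomorphic. The same holds for the moduli spaces, which therefore have equal classes in the Grothendieck ring of varieties. This extends a theorem of Fedorov, Soibelman and Soibelman on vector bundles over curves. To handle singularities and stabilizers we integrate a vector field on the moduli of $\lambda$-connections along the attracting sets of the scaling action.
\end{abstract}

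\section{Introduction}

Let $X$ be a smooth connected complex projective variety with a base point $x$, and let $G$ be a reductive group. Simpson \cite{Sim94} attaches to these data two quasi-projective $G$-schemes. The first, $R_\dR$, parametrizes principal $G$-bundles on $X$ with an integrable connection and a frame at $x$. The second, $R_\Dol$, parametrizes framed semistable $G$-Higgs bundles with vanishing rational Chern classes. We write $\CM_\dR,\CM_\Dol$ for the quotient stacks and $M_\dR,M_\Dol$ for the good quotients. By non-abelian Hodge theory $M_\dR$ and $M_\Dol$ are homeomorphic. The homeomorphism is transcendental, and the two varieties fail to be isomorphic already for $G=\Gm$ on a curve of positive genus. One may still ask whether they have the same motivic invariants.

Two kinds of results are known, both for curves. For the smooth moduli spaces of coprime rank and degree, Hausel and Thaddeus \cite{HT} proved the equality of $E$-polynomials, and Hoskins and Pepin Lehalleur \cite{HPL} an isomorphism of motives. These arguments, like Nakajima's for quiver varieties \cite[Appendix]{CBV}, rest on the theory of $\Gm$-actions on smooth varieties \cite{BB}. For the singular stacks and $G=\GL_n$, Fedorov, Soibelman and Soibelman \cite{FSS} proved $[\CM_\dR]=[\CM_\Dol]$ in a completed Grothendieck ring, and computed this class. In the same setting the Borel--Moore homology of the Betti and Dolbeault stacks is compared in \cite{DHS}. The method of \cite{FSS} uses the decomposition of a vector bundle on a curve into indecomposable summands, and leaves the question open for other groups and in higher dimension.

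Our main result answers it for all $X$ and $G$, without completing or localizing. Write $\KVar$ and $\KSt$ for the Grothendieck rings of varieties and of stacks.

\begin{thm}\label{main}
There are chains of closed subsets
\[ M_\dR=Z^0_\dR\supset\dots\supset Z^{N+1}_\dR=\emptyset,\qquad M_\Dol=Z^0_\Dol\supset\dots\supset Z^{N+1}_\Dol=\emptyset \]
with the following property. Let $S^i_\dR\subset R_\dR$ and $S^i_\Dol\subset R_\Dol$ be the preimages of the differences $Z^i\setminus Z^{i+1}$. Then for every $i$ there is a $G$-equivariant isomorphism $S^i_\dR\cong S^i_\Dol$, which extends to the formal completions of $R_\dR$ and $R_\Dol$ along these subsets. In particular
\begin{gather*}
[R_\dR]=[R_\Dol]\quad\text{and}\quad[M_\dR]=[M_\Dol]\quad\text{in }\KVar,\\
[\CM_\dR]=[\CM_\Dol]\quad\text{in }\KSt.
\end{gather*}
\end{thm}

The proof also compares invariants which are not determined by a class in $\KVar$. Recall that scaling a connection or a Higgs field by $t$ and letting $t\to0$ produces a $\Gm$-fixed point $p$ of $M_\Dol$, see Section \ref{hodge}. Let $W_\dR(p)\subset M_\dR$ and $W_\Dol(p)\subset M_\Dol$ be the sets of points with limit $p$.

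\begin{cor}\label{maincor}
\begin{enumerate}
\item[(i)] The motives with compact support of $M_\dR$ and $M_\Dol$ are isomorphic in Voevodsky's category $\DM(\BC,\BZ)$.
\item[(ii)] The stacks $\CM_\dR$ and $\CM_\Dol$ have isomorphic integral Chow groups. Their rational Borel--Moore homology groups are isomorphic as mixed Hodge structures.
\item[(iii)] There is a bijection between the irreducible components of $M_\dR$ and of $M_\Dol$ under which corresponding components are birational.
\item[(iv)] For every fixed point $p$ the varieties $W_\dR(p)$ and $W_\Dol(p)$ are isomorphic.
\end{enumerate}
\end{cor}

The sets in (iv) were studied for curves in \cite{Sim10}. For a stable $\SL_n$-Higgs bundle $p$ on a curve they are affine spaces, which Collier and Wentworth \cite{CW} identify biholomorphically by the conformal limit. In general they can be singular.

Both moduli problems are fibers of the family of $\lambda$-connections over $\BA^1$. Simpson \cite{Sim97} showed that this family is locally a product, so that $\partial/\partial\lambda$ lifts locally to a vector field. Its flow has no reason to be algebraic. The new point is that an invariant homogeneous lift becomes locally nilpotent along an attracting set of the scaling action, even on the framed moduli space, where limits need not exist. This takes the place of smoothness in the arguments mentioned above.

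\medskip
\textit{Conventions:} Schemes are separated and of finite type over $\BC$, and points are closed points unless we say otherwise. Locally closed subsets carry their reduced structure. Reductive groups need not be connected.

\section{Grothendieck rings and piecewise trivial families}

In this section we fix our notation for motivic classes and record what follows once a family over $\BA^1$ has been cut into products. The arguments are standard.

The ring $\KVar$ is generated by the isomorphism classes $[Y]$ of schemes, subject to $[Y]=[Z]+[Y\setminus Z]$ for closed subschemes $Z\subset Y$. We put $\BL=[\BA^1]$. The ring $\KSt$ is defined in \cite{Eke} from algebraic stacks of finite type with affine stabilizers, by the same relation and one for vector bundles. It maps to the completed ring used in \cite{FSS}. We will only need the first relation.

A \textit{$G$-family} is a $G$-scheme $Y$ with an invariant function $\lambda:Y\to\BA^1$. Its fiber over $c\in\BC$ is denoted by $Y_c$.

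\begin{defn}
A $G$-family $Y$ is \textit{piecewise trivial} if there is a chain of $G$-stable closed subsets $Y=Y^0\supset\dots\supset Y^{N+1}=\emptyset$ such that each $Y^i\setminus Y^{i+1}$ is isomorphic as a $G$-family to $T^i\times\BA^1$, for some $G$-scheme $T^i$.
\end{defn}

In this case the classes of $Y_c$ and of the quotient stack $Y_c/G$ are independent of $c$. One can say more.

\begin{lemma}\label{motive}
Let $Y$ be a piecewise trivial $G$-family.
\begin{enumerate}
\item[(i)] The motive with compact support of $Y_c$ and the mixed Hodge structures $H^*_c(Y_c,\BQ)$ are independent of $c$ up to isomorphism.
\item[(ii)] If $Y$ has a $G$-linearized ample line bundle, the same holds for the Chow groups of the stack $Y_c/G$ and for the mixed Hodge structures on its Borel--Moore homology.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the six operations on the integral categories $\DM_{\mathrm{cdh}}$ of \cite{CD}. Let $q:\BA^1\to\Spec\BC$ be the structure map. By homotopy invariance $q^*$ is fully faithful, so its essential image is closed under extensions. By localization and base change, $\lambda_!\mathbf 1_Y$ is a successive extension of objects in this image, one for each piece $T^i\times\BA^1$. Hence $\lambda_!\mathbf 1_Y\cong q^*C$ for some $C$. Restricting to $c$ gives $a_!\mathbf 1\cong C$, where $a$ is the structure map of $Y_c$. The motive with compact support of $Y_c$ is $a_*a^!\mathbf 1$, the dual of $a_!\mathbf 1$. The same argument applies to mixed Hodge modules \cite{Sai}. This proves (i).

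In any given degree the groups in (ii) are, up to a shift and a Tate twist, those of $(Y_c\times U)/G$. Here $U$ is an open subset of a representation of $G$, with complement of large codimension, such that $U\to U/G$ is a principal bundle \cite{EG}. The linearization ensures that $(Y\times U)/G$ is a scheme. It is piecewise trivial with pieces $(T^i\times U)/G\times\BA^1$. Now apply (i): the motive with compact support determines the Chow groups, and Borel--Moore homology is dual to $H^*_c$.
\end{proof}

We will obtain products from the slice theorem for locally nilpotent derivations, see for example \cite{Fre}. We recall its proof, since our rings need not be reduced.

\begin{lemma}\label{slice}
Let $\xi$ be a locally nilpotent derivation of a commutative $\BC$-algebra $B$, and let $\lambda\in B$ satisfy $\xi(\lambda)=1$. Then $B$ is the polynomial ring in $\lambda$ over $\ker\xi$.
\end{lemma}

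\begin{proof}
If $\xi^{n+1}(b)=0$, then $\xi^n(b)\in\ker\xi$, and $b-\xi^n(b)\lambda^n/n!$ is killed by $\xi^n$. By induction on $n$ the powers of $\lambda$ span $B$ over $\ker\xi$. Applying $\xi^n$ to a relation $\sum_{j\le n}c_j\lambda^j=0$ with $c_j\in\ker\xi$ gives $c_n=0$, so they are independent.
\end{proof}

\section{Motives of contracting families}\label{contr}

We now prove a criterion for piecewise triviality. It requires neither smoothness nor finite stabilizers.

Let $Y$ be a $G$-family with an action of $\Gm$ which commutes with $G$ and satisfies $\lambda(ty)=t\lambda(y)$. A function $f$ has \textit{degree} $d$ if $f(ty)=t^df(y)$, so $\lambda$ has degree $1$. Our first assumption is the following.

\begin{enumerate}
\item[(C1)] There is an affine morphism $\varphi:Y\to\BP^N$ which is $G$-invariant, and $\Gm$-equivariant for an action
\[ t\cdot[z_0:\dots:z_N]=[t^{w_0}z_0:\dots:t^{w_N}z_N],\qquad w_0\le\dots\le w_N. \]
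\end{enumerate}

The relative spectrum $M$ of $(\varphi_*\CO_Y)^G$ over $\BP^N$ is then a good quotient $\pi:Y\to M$. The maps $\varphi$ and $\lambda$ and the $\Gm$-action descend to $M$, and we keep the same letters for them. We assume furthermore:

\begin{enumerate}
\item[(C2)] For every $m\in M$ the limit $\ell(m)=\lim_{t\to0}tm$ exists in $M$.
\item[(C3)] For every $y\in Y_0$ with closed $G$-orbit there is a $\BC$-derivation $\CO_{Y,y}\to\widehat\CO_{Y,y}$ sending $\lambda$ to $1$.
\end{enumerate}

For $0\le i\le N$ let $U^i\subset Y$ be the affine open set $\varphi^{-1}(z_i\ne0)$. Put
\[ M^i=\{m\in M\mid z_0=\dots=z_{i-1}=0\text{ and }z_i\ne0\text{ at }\varphi(m)\},\qquad S^i=\pi^{-1}(M^i). \]
The $M^i$ are the successive differences of the chain of closed subsets $\{z_0=\dots=z_{i-1}=0\}$ of $M$, and $S^i$ is closed in $U^i$. Since the weights $w_j$ are in increasing order, passing to the limit in $\BP^N$ does not change the position of the first non-zero coordinate. Therefore
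\begin{equation}\label{limit}
\ell(M^i)\subset M^i.
\end{equation}

\begin{lemma}\label{field}
The graded algebra $A=\CO(U^i)$ has a $G$-invariant derivation $\xi$ of degree $-1$ with $\xi(\lambda)=1$.
\end{lemma}

\begin{proof}
Evaluating vector fields on $\lambda$ defines a map $\mathcal{H}om(\Omega_Y,\CO_Y)\to\CO_Y$. Its image is a coherent ideal $\mathcal J$, stable under $G\times\Gm$. We claim that its zero set $\Sigma$ is empty.

Suppose it is not. As $\pi$ is a good quotient, $\pi(\Sigma)$ is closed. It is also $\Gm$-stable, so it contains $\ell(m)$ for some $m$, and $\lambda(\ell(m))=0$. The closed $G$-stable set $\Sigma\cap\pi^{-1}(\ell(m))$ is non-empty, and hence contains a point $y\in Y_0$ with closed orbit. Since $\Omega_{Y,y}$ is finitely presented and completion is flat, we have
\[ \Hom(\Omega_{Y,y},\widehat\CO_{Y,y})=\Hom(\Omega_{Y,y},\CO_{Y,y})\otimes\widehat\CO_{Y,y}. \]
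So (C3) says that $\mathcal J_y$ generates the unit ideal of $\widehat\CO_{Y,y}$. This contradicts $y\in\Sigma$.

As $U^i$ is affine, it follows that the map $\Der(A)\to A$, $\xi\mapsto\xi(\lambda)$, is surjective. It is $G$-equivariant and raises degrees by one. Moreover $\Der(A)$ is a rational $G\times\Gm$-module, because it embeds into $\Hom_\BC(V,A)$ for any finite dimensional submodule $V$ generating $A$. The group $G\times\Gm$ is reductive, so $1\in A$ has a $G$-invariant preimage of degree $-1$.
\end{proof}

\begin{prop}\label{product}
Assume (C1), (C2) and (C3). For every $i$ there is an ideal $I\subset\CO(U^i)^G$ with zero set $M^i$, together with isomorphisms of $G$-families
\[ \Spec\big(\CO(U^i)/I^n\CO(U^i)\big)\cong T^i_n\times\BA^1,\qquad n\ge1, \]
which are compatible as $n$ varies. In particular $Y$ and $M$ are piecewise trivial, and the formal completion of $Y_c$ along $S^i\cap Y_c$, with its $G$-action, is independent of $c$. In the resulting trivialization of $M^i$ the map $\ell$ is constant along the factor $\BA^1$.
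\end{prop}

\begin{proof}
Let $A$ and $\xi$ be as in Lemma \ref{field}. We define $I\subset A^G$ to be the ideal generated by the functions $z_j/z_i$ with $j<i$ and by all homogeneous elements of $A^G$ of negative degree.

The zero set of $I$ in $\Spec A^G$ is clearly contained in $M^i$. Conversely let $m\in M^i$, and let $f\in A^G$ have degree $d<0$. By (\ref{limit}) the point $\ell(m)$ lies in $\Spec A^G$. Hence $f(tm)=t^df(m)$ has a finite limit as $t\to0$, which forces $f(m)=0$. So the zero set of $I$ is $M^i$, and that of $IA$ is $S^i$.

The derivation $\xi$ preserves $A^G$. All our generators of $I$ have degree at most $0$, since $z_j/z_i$ has degree $w_j-w_i$. Thus $\xi$ sends them to invariants of negative degree, and we obtain $\xi(I)\subset I$. Consequently $\xi$ induces a derivation of each of the graded $G$-algebras
\[ B_n=A/I^nA. \]

We claim that this derivation is locally nilpotent. Decompose $A=\bigoplus_\rho A_\rho$ into isotypic components for $G$. Each $A_\rho$ is a finitely generated graded $A^G$-module, by the finiteness theorem for modules of covariants \cite[\S3]{PV}. The corresponding component of $B_n$ is $A_\rho/I^nA_\rho$. It has a finite filtration with quotients $I^kA_\rho/I^{k+1}A_\rho$, and these are finitely generated graded modules over $A^G/I$. By construction $A^G/I$ has no elements of negative degree. It follows that the degrees occurring in $A_\rho/I^nA_\rho$ are bounded below. Being $G$-invariant, $\xi$ preserves this component, and it lowers degrees by one. Every element of $B_n$ is a finite sum of homogeneous elements of such components, so the claim follows.

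Lemma \ref{slice} now gives
\[ B_n=C_n[\lambda],\qquad C_n=\ker(\xi:B_n\to B_n). \]
The subalgebras $C_n$ are $G$-stable, and $B_{n+1}\to B_n$ maps $C_{n+1}$ to $C_n$. So we may take $T^i_n=\Spec C_n$. Reducing modulo $\lambda-c$ and letting $n$ grow gives the statement on formal completions. Passing to reduced schemes trivializes $S^i$. Taking invariants gives $A^G/I^n=C_n^G[\lambda]$, which trivializes $M^i$ together with its formal neighborhood.

Finally, for $m\in M^i$ the point $\ell(m)$ is determined by the values at $m$ of the elements of degree $0$ in $A^G/I$. These elements are killed by $\xi$, as there is nothing in degree $-1$. They therefore lie in $C_1^G$, and $\ell$ is constant along $\BA^1$.
\end{proof}

\begin{rem}
The lower bound on the degrees depends on $\rho$. In general $B_n$ has elements of arbitrarily negative degree, and points of $S^i$ have no limit in $Y$. This is why $\xi$ has to be chosen $G$-invariant.

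Neither (C2) nor (C3) can be dropped, even for trivial $G$. The family $u\lambda=1$, with $u$ of degree $-1$, violates only (C2) and has $Y_0=\emptyset$. The family $uv=\lambda^2$, with $u,v$ of degree $1$, violates only (C3) and has $[Y_1]=\BL-1$, $[Y_0]=2\BL-1$.
\end{rem}

\section{Hodge moduli spaces}\label{hodge}

Here we collect what we need about the moduli of $\lambda$-connections. The results are due to Simpson \cite{Sim92,Sim94,Sim97}; the idea of using $\lambda$-connections goes back to Deligne.

Let $S$ be a scheme with a function $\lambda$, and let $E$ be a vector bundle on $X\times S$. An \textit{integrable $\lambda$-connection} on $E$ is an $\CO_S$-linear map $\nabla:E\to E\otimes\Omega^1_{X\times S/S}$ with
\[ \nabla(fe)=f\nabla(e)+\lambda\,e\otimes df,\qquad\nabla^2=0. \]
For $\lambda=1$ this is an integrable connection, and for $\lambda=0$ a Higgs field. An integrable $\lambda$-connection on a principal $G$-bundle $P$ consists of one on each associated vector bundle, compatibly with tensor products and with morphisms of representations. We fix a polarization of $X$ and always require that, over each point of $S$, the associated bundles have vanishing rational Chern classes and are semistable as bundles with $\lambda$-connection. This is automatic where $\lambda\neq0$. A \textit{frame} is a trivialization $\beta$ of $P$ over $\{x\}\times S$.

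\begin{thm}[Simpson]\label{simpson}
\begin{enumerate}
\item[(a)] Framed $G$-bundles with integrable $\lambda$-connection have no non-trivial automorphisms, and are represented by a quasi-projective $G$-family $\lambda:R_\Hod\to\BA^1$. Its fibers over $0$ and $1$ are $R_\Dol$ and $R_\dR$. The group $\Gm$ acts by
\[ t\cdot(\lambda,P,\nabla,\beta)=(t\lambda,P,t\nabla,\beta). \]
\item[(b)] There is a good quotient $R_\Hod\to M_\Hod$ by $G$, with fibers $M_\Dol$ and $M_\dR$ over $0$ and $1$. The scheme $M_\Hod$ has a $\Gm$-linearized ample line bundle.
\item[(c)] For every $m\in M_\Hod$ the limit $\lim_{t\to0}tm$ exists.
\item[(d)] If $(P,\theta,\beta)\in R_\Dol$ has closed $G$-orbit, then $(P,\theta)$ admits a harmonic metric.
\end{enumerate}
\end{thm}

Parts (a) and (b) come from the construction in \cite[\S4]{Sim97}, which is based on \cite{Sim94}. The polarization is built from determinants of cohomology of an associated vector bundle, which scaling $\nabla$ does not change; this gives the linearization, cf.\ \cite[\S11]{Sim97}. Part (c) is proved in \cite[\S10]{Sim97}. For (d) see \cite[Part II, \S9]{Sim94} and \cite{Sim92}.

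We will use (d) in the following form. A harmonic metric provides two operators
\[ D''=\bar\partial+\theta,\qquad D'=\partial+\bar\theta \]
on smooth forms with values in any bundle associated with $P$. Here $\partial+\bar\partial$ is the metric connection and $\bar\theta$ is the adjoint of $\theta$. They are compatible with tensor products and with morphisms of representations, and satisfy
\begin{equation}\label{squares}
(D')^2=(D'')^2=D'D''+D''D'=0.
\end{equation}
Let $\mathcal A^\bullet$ be the graded Lie algebra of smooth forms with values in $\ad P$. Then $D'$ and $D''$ are derivations of $\mathcal A^\bullet$, and by \cite[Lemma 2.2]{Sim92} the inclusion
\begin{equation}\label{formal}
(\ker D',D'')\hookrightarrow(\mathcal A^\bullet,D'')
\end{equation}
is a quasi-isomorphism.

\begin{lemma}\label{c12}
The family $R_\Hod$ satisfies (C1) and (C2).
\end{lemma}

\begin{proof}
By (b) we can embed $M_\Hod$ equivariantly as a locally closed subscheme of a projective space with a linear $\Gm$-action. Let $\overline M$ be its closure. The ideal of the boundary $\overline M\setminus M_\Hod$ is $\Gm$-stable. Choose a basis of eigenvectors $f_0,\dots,f_N$ of its part of some large degree. Their common zero set on $\overline M$ is the boundary, so they define an equivariant morphism $M_\Hod\to\BP^N$. This morphism is affine, because the preimage of $\{z_i\neq0\}$ is the affine scheme $\overline M\setminus\{f_i=0\}$. After ordering the $f_i$ by weight and composing with the affine map $R_\Hod\to M_\Hod$ we obtain (C1). Condition (C2) is (c).
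\end{proof}

\section{The main argument}

It remains to verify (C3). The next proposition is the framed form of Simpson's local triviality theorem \cite[\S9]{Sim97}. It follows from the method of Goldman and Millson \cite{GM}, as adapted to Higgs bundles in \cite[Part II, \S10]{Sim94}. Since we need it for $R_\Hod$ and not only for $M_\Hod$, we include a proof.

\begin{prop}\label{local}
Let $r=(P,\theta,\beta)\in R_\Dol$ have closed $G$-orbit. Then there is an isomorphism of $\BC[[\lambda]]$-algebras
\[ \widehat\CO_{R_\Hod,r}\cong\widehat\CO_{R_\Dol,r}[[\lambda]]. \]
\end{prop}

\begin{proof}
Let $B$ be an Artin local $\BC$-algebra with maximal ideal $\m$. For a differential graded Lie algebra $L$ we write
\[ \MC_L(B)=\{u\in L^1\otimes\m\mid du+\tfrac12[u,u]=0\}. \]
The group $\exp(L^0\otimes\m)$ acts on this set by gauge transformations. If we are also given a homomorphism $L^0\to\g=\operatorname{Lie}G$, we put
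\[ F_L(B)=\big(\MC_L(B)\times\exp(\g\otimes\m)\big)\big/\exp(L^0\otimes\m). \]
By \cite[Theorem 2.4]{GM} a quasi-isomorphism $K\to L$ induces an equivalence between the action groupoids of $\MC_K(B)$ and $\MC_L(B)$. If it commutes with the maps to $\g$, it therefore induces bijections $F_K(B)\to F_L(B)$, natural in $B$.

Choose a harmonic metric on $(P,\theta)$. We adjoin to $\mathcal A^\bullet$ an element $\delta$ of degree $1$ and set
\[ L=\mathcal A^\bullet\oplus\BC\delta,\qquad da=D''a,\quad d\delta=0,\quad[\delta,a]=D'a,\quad[\delta,\delta]=0 \]
for $a\in\mathcal A^\bullet$. By (\ref{squares}) this is a differential graded Lie algebra. Evaluation at $x$ and the frame $\beta$ give a homomorphism $L^0\to\g$. An element $\eta+l\delta$, with $\eta\in\mathcal A^1\otimes\m$ and $l\in\m$, lies in $\MC_L(B)$ if and only if
\begin{equation}\label{mc}
(D''+lD'+\eta)^2=D''\eta+lD'\eta+\tfrac12[\eta,\eta]=0.
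\end{equation}
Gauge transformations act by conjugating the operator $D''+lD'+\eta$.

We claim that $F_L$ is pro-represented by $\widehat\CO_{R_\Hod,r}$, with $\lambda$ corresponding to $l$. A $B$-point of $R_\Hod$ centered at $r$ consists of an element $l\in\m$ and a framed bundle with integrable $l$-connection $\nabla$ on $X\times\Spec B$ which deforms $r$. Semistability and the Chern classes only depend on the closed fiber, and by GAGA we may work holomorphically. The underlying $C^\infty$ deformation of $P$ is trivial, and we choose a trivialization. On each associated bundle, the sum of the new $\bar\partial$-operator and of $\nabla$ reduces to $D''$ modulo $\m$ and satisfies the Leibniz rule for $\bar\partial+l\partial$. The same is true of $D''+lD'$. Their difference is thus linear over functions, and by compatibility with tensor products it is given by some $\eta\in\mathcal A^1\otimes\m$.

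Conversely, for any $\eta$ consider the components of (\ref{mc}) of types $(0,2)$, $(1,1)$ and $(2,0)$. They say, in this order, that the $(0,1)$-part of $D''+lD'+\eta$ is a holomorphic structure, that its $(1,0)$-part is a holomorphic $l$-connection, and that this $l$-connection is integrable. The frame differs from $\beta$ by an element of $\exp(\g\otimes\m)$, and the trivialization is unique up to $\exp(L^0\otimes\m)$. This proves the claim.

Now let $K=\ker D'\oplus\BC\delta\subset L$. By (\ref{formal}) the inclusion is a quasi-isomorphism, so $F_K\cong F_L$, compatibly with $l$. But $\delta$ is closed and central in $K$, and hence
\[ F_K(B)=F_{\ker D'}(B)\times\m, \]
where the second coordinate is $l$. The first factor is the subfunctor $l=0$, which is pro-represented by $\widehat\CO_{R_\Dol,r}$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The derivation $\partial/\partial\lambda$ of the ring in Proposition \ref{local} shows that $R_\Hod$ satisfies (C3). By Lemma \ref{c12} we can therefore apply Proposition \ref{product} to $Y=R_\Hod$. Let $Z^i_\dR$ and $Z^i_\Dol$ be the fibers over $1$ and $0$ of the closed subset $\{z_0=\dots=z_{i-1}=0\}$ of $M_\Hod$. Then $S^i_\dR$ and $S^i_\Dol$ are the fibers of $S^i$, and the proposition identifies them $G$-equivariantly together with their formal neighborhoods. It also identifies the two fibers of $M^i$. Summing over $i$ the classes of the pieces, of their good quotients and of their quotient stacks gives the three equalities.
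\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
Parts (i) and (ii) follow from Lemma \ref{motive} applied to $M_\Hod$ and $R_\Hod$. For the latter, $\varphi^*\CO(1)$ is a $G$-linearized ample line bundle.

The isomorphisms between the formal neighborhoods of the pieces give a bijection between the scheme-theoretic points of $M_\dR$ and $M_\Dol$ which preserves completed local rings. The generic points of the components are those whose local ring has dimension zero. They therefore correspond to each other and have isomorphic residue fields, which is (iii).

For (iv) suppose $p\in M^i$. By (\ref{limit}) the set $\ell^{-1}(p)$ is contained in $M^i$, where it is cut out by prescribing the values of the functions of degree $0$. By the last statement of Proposition \ref{product} it is a product with $\BA^1$. Its fibers over $1$ and $0$ are $W_\dR(p)$ and $W_\Dol(p)$.
\end{proof}

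Because Proposition \ref{product} allows disconnected groups, the theorem extends to global quotient orbifolds. On a curve this is the usual way to encode parabolic structures with rational weights.

\begin{cor}
Let a finite group $\Gamma$ act faithfully on $X$, preserving the polarization. The stack of $\Gamma$-equivariant $G$-bundles with integrable connection is piecewise isomorphic to the stack of $\Gamma$-equivariant semistable $G$-Higgs bundles whose rational Chern classes on $X$ vanish.
\end{cor}

\begin{proof}
Choose $x$ with trivial stabilizer, and let $R'$ parametrize integrable $\lambda$-connections with a frame at every point of $\Gamma x$. It is a torsor over $R_\Hod$ under $G^{|\Gamma|-1}$, and the reductive group $H=G^{\Gamma}\rtimes\Gamma$ acts on it with good quotient $M_\Hod/\Gamma$. A power of the tensor product of the $\Gamma$-translates of the line bundle in Theorem \ref{simpson}(b) descends to this quotient. So (C1) and (C2) hold as in Lemma \ref{c12}. A point with closed $H$-orbit maps to a point of $R_\Hod$ with closed $G$-orbit, and $R'\to R_\Hod$ is smooth. Hence Proposition \ref{local} gives (C3), and $R'$ is a piecewise trivial $H$-family.

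It follows that the fixed scheme $(R')^\Gamma$ is a piecewise trivial family for the diagonal subgroup $G\subset H$. A fixed point is an object with frame-preserving isomorphisms to all its $\Gamma$-translates. These are unique by Theorem \ref{simpson}(a), so they satisfy the cocycle condition. Thus $(R')^\Gamma$ parametrizes equivariant objects with a frame at $x$, and the two stacks are the quotients by $G$ of its fibers over $1$ and $0$.
\end{proof}

\end{document}
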